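\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb C}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\He}{\mathcal H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{$\mathcal C^{2,\alpha}$ regularity of continuous solutions to the complex Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32W20, 35B65}

\begin{document}

\begin{abstract}
We prove that every continuous solution of $\det(u_{i\bar j})=f$ with $0<f\in\mathcal C^\al$ is $\mathcal C^{2,\al}$ off a closed set of measure zero. This set is empty if $u\in W^{2,n(n-1)}$, or if $u$ lies in the little H\"older class of exponent $2-2/n$. We also find exactly which moduli of continuity of $u$ make zero boundary values imply interior regularity. H\"older continuity is enough.
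\end{abstract}

\maketitle

\section{introduction}

The Schauder theory of the \emph{real} Monge--Amp\`ere equation rests on the following result.

\begin{theorem}[Caffarelli \cite{Caf}]\label{caf}
Let $u$ be a convex solution of $\det(u_{ij})=f$ in a bounded convex domain $\Om\subset\mathbb R^n$, where $f\in\mathcal C^\al(\bar\Om)$ is positive and $0<\al<1$. If $u$ vanishes on $\pa\Om$, then $u$ is $\mathcal C^{2,\al}$ in the interior.
\end{theorem}

Pogorelov's example shows that the boundary condition cannot be dropped. Even without it the singular set is small: by a theorem of Mooney \cite{Mo} its $(n-1)$-dimensional measure is zero. Convexity is essential in both proofs.

We study the \emph{complex} equation
\begin{equation}\label{ma}
\det(u_{i\bar j})=f\quad\text{in a domain }\Om\subset\C^n,\quad n\ge2 .
\end{equation}
A \emph{solution} will always be a continuous plurisubharmonic (psh) function satisfying \eqref{ma} in the sense of Bedford and Taylor. Throughout, $0<\al<1$ and $0<f\in\mathcal C^\al(\Om)$, and H\"older classes on open sets are local. A point is \emph{regular} if $u$ is $\mathcal C^{2,\al}$ near it. The other points form the relatively closed set $\Sing(u)$. It can be nonempty for analytic $f$, as shown by B\l ocki's example \cite{B2}
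\begin{equation}\label{pog}
u(z)=(1+|z_1|^2)\,|z'|^{2-2/n},\qquad z'=(z_2,\dots,z_n).
\end{equation}

Dinew, Zhang and Zhang \cite{DZZ} proved that $\Sing(u)$ is empty when $u\in\mathcal C^{1,1}$. The hypothesis was weakened to $\Delta u\in L^\infty$ by Y. Wang \cite{Wa}, and to $u\in\mathcal C^{1,\beta}$ with $\beta$ close to $1$ by Li, Li and Zhang \cite{LLZ}. The best result so far, which answers a question from \cite{DZZ}, is very recent.

\begin{theorem}[Deng, Hu, Huang, Liu, Sheng and Zhang \cite{DHH}]\label{dhh}
A solution of class $\mathcal C^{1,\beta}$ with $\beta>1-2/n$ belongs to $\mathcal C^{2,\al}(\Om)$.
\end{theorem}

In the Sobolev scale, B\l ocki and Dinew \cite{BD} obtained regularity for $u\in W^{2,p}$ with $p>n(n-1)$ and $f\in\mathcal C^{1,1}$. Global $\mathcal C^{2,\al}$ estimates are now known on compact K\"ahler manifolds \cite{LWZ} and on strongly pseudoconvex domains with $\mathcal C^3$ boundary \cite{HZ}. On the negative side, J. Wang and W. Wang \cite{WW} constructed, with $f=1$, a bounded discontinuous weak solution that is nowhere differentiable. They also found a continuous singular solution with zero boundary values on a hyperconvex domain. Thus the literal analogue of Theorem \ref{caf}, which B\l ocki had asked about \cite[Question 23]{DGZ}, is false.

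Our main result begins with nothing but the continuity of $u$.

\begin{theorem}\label{main}
Let $u$ be a solution of \eqref{ma}.
\begin{itemize}
\item[(a)] A point $x$ is regular if and only if some strictly psh $\mathcal C^2$ function touches $u$ from below at $x$.
\item[(b)] The closed set $\Sing(u)$ has Lebesgue measure zero.
\item[(c)] The set $\Sing(u)$ is empty if $\Delta u\in L^{n(n-1)}_{loc}(\Om)$. It is also empty if $u\in\mathcal C^1(\Om)$ and, locally uniformly, $|Du(z)-Du(z')|=o(|z-z'|^{1-2/n})$.
\end{itemize}
\end{theorem}

\begin{remark}
By the first example of \cite{WW} mentioned above, continuity cannot be replaced by boundedness in (b). The function \eqref{pog} lies in $\mathcal C^{1,1-2/n}$ (it is Lipschitz if $n=2$) and its Laplacian is in $L^p_{loc}$ for all $p<n(n-1)$. So both conditions in (c) are sharp. In $\C^2$, part (c) says that $\mathcal C^1$ solutions and $W^{2,2}$ solutions are classical. For the critical Sobolev exponent in the real case see \cite{CM}. We do not determine the Hausdorff dimension of $\Sing(u)$.
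\end{remark}

Next we determine when Theorem \ref{caf} does carry over. A \emph{modulus} is a continuous, strictly increasing function $\om$ on $[0,1]$ with $\om(0)=0$ and $\om(r)\ge r$. We say that $u$ has modulus $\om$ on a set if $|u(z)-u(z')|\le\om(|z-z'|)$ there whenever $|z-z'|\le1$. The relevant condition is
\begin{equation}\label{Q}
\int_0^{1/2}\frac{\log(1/\om(r))}{r\log^2r}\,dr=\infty .\tag{Q}
\end{equation}
It holds for all H\"older moduli. If $\om(r)=r^{(\log\log(1/r))^{-s}}$ for small $r$, with $s>0$, it holds exactly when $s\le1$.

\begin{theorem}\label{second}
{\rm(a)} Let $u$ be a solution in a bounded domain $\Om$ which has, on each compact subset, a modulus satisfying \eqref{Q}. Let $v$ be psh in $\Om$ with $\limsup_{z\to\pa\Om}(v-u)\le0$. Then every point at which $u<v$ is regular. In particular, if $u$ tends to $0$ at $\pa\Om$, then $u\in\mathcal C^{2,\al}(\Om)$.

{\rm(b)} For every modulus $\om$ violating \eqref{Q} and every $n\ge2$ there are a bounded hyperconvex domain $\Om\subset\C^n$ and a solution of $\det(u_{i\bar j})=1$ which vanishes on $\pa\Om$, has modulus $C\om$ on $\bar\Om$, and is not in $\mathcal C^2(\Om)$.
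\end{theorem}

\begin{corollary}\label{lip}
Let $\Om$ be a bounded pseudoconvex domain with Lipschitz boundary and let $f\in\mathcal C^\al(\bar\Om)$ be positive. Then the solution with zero boundary values belongs to $\mathcal C^{2,\al}(\Om)$.
\end{corollary}

This covers all bounded convex domains (for smooth $f$ compare \cite{B3}) and all smoothly bounded weakly pseudoconvex ones.

We work with the difference $u_r-u$ between $u$ and its mollification. Estimating such a difference at a contact point is the method of Hu and Sheng \cite{HS} and of \cite{DHH}. Our proof of Theorem \ref{main}(a) and the barrier in Proposition \ref{one} are variants of their arguments, and like \cite{DHH} we finish by applying \cite{LLZ}. When $\Delta f^{1/n}$ is bounded below, Theorem \ref{main}(a) also follows from \cite{HS} by scaling. Our main new tool is a maximum principle in the pair $(z,\log r)$. In its proof the radius is allowed to depend on $z$, as in Kiselman's minimum principle \cite{Ki} and Demailly's regularization \cite{De}. The examples in Theorem \ref{second}(b) use the construction of \cite{WW}; what we add is the choice of the source measure and the estimate of the modulus.

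\section{preliminaries}

We write $\He\varphi=(\varphi_{i\bar j})$ and $H[\xi]=\sum H_{i\bar j}\xi_i\bar\xi_j$ for a Hermitian matrix $H$. Also $a\cdot y=\sum a_jy_j$ and $B_R=B(0,R)$.

\begin{theorem}[\cite{BT1,BT2} Comparison principle]
Let $u,v$ be locally bounded psh functions on a bounded open set $D$. If $\limsup_{z\to\pa D}(v-u)\le0$ and $\det\He v\ge\det\He u$ as measures, then $v\le u$.
\end{theorem}

We use three more facts from \cite{BT1,BT2}. The Dirichlet problem in a ball, with continuous boundary values and continuous density $\ge0$, has a continuous solution. Monge--Amp\`ere measures converge weakly under uniform convergence. For locally bounded psh functions they do not charge pluripolar sets.

The comparison principle implies that, for a solution $u$,
\begin{equation}\label{visc}
\det\He\psi(z_0)\le f(z_0)\quad\text{if $\psi\in\mathcal C^2$ touches $u$ from below at $z_0$ and $\He\psi(z_0)\ge0$.}
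\end{equation}

\begin{theorem}[\cite{LLZ}, Theorem 1.2]\label{llz}
If a solution belongs to $\mathcal C^{1,\beta}$ with $\beta>1-\frac{\al}{n(2+\al)-1}$, then it belongs to $\mathcal C^{2,\al}(\Om)$.
\end{theorem}

Fix a smooth radial function $\rho$ of integral one, nonincreasing in $|y|$ and positive exactly on $B_1$. Put
\[
u_r(z)=\int u(z+ry)\rho(y)\,dy,\qquad w(z,r)=u_r(z)-u(z),\qquad U(z,t)=u_{e^t}(z).
\]
The function $U$ is smooth. The function $w$ is nonnegative, increases with $r$, and tends to $0$ locally uniformly as $r\to0$. It is well known (see \cite{GLZ}) that for any continuous density $f\ge0$
\begin{equation}\label{sub}
\det\He u_r(z)\ge\inf_{B(z,r)}f .
\end{equation}
Let $\tilde\rho(y)=\int_{|y|}^\infty s\rho(s)\,ds$, so that $\tilde\rho\le\rho/2$ and $\tilde\rho>0$ on $B_1$. Integration by parts gives $\pa_ru_r(z)=r^{1-2n}\int\tilde\rho((y-z)/r)\,\Delta u(dy)$. Hence
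\begin{equation}\label{lap}
0\le\pa_ru_r\le\frac r2\,\Delta u_r,\qquad
\Delta u_{r/2}(z)\le Cr^{-2n}\Delta u\big(B(z,r/2)\big)\le Cr^{-2}w(z,r).
\end{equation}
Suppose that $w(\cdot,r)\le Cr^b$ on an open set for all small $r$. Then \eqref{lap} gives $\Delta u(B(z,r))\le Cr^{2n-2+b}$, and the usual estimates for Newtonian potentials show that on this set
\begin{equation}\label{morrey}
u\in\mathcal C^b\ \text{ if }0<b<1,\qquad u\in\mathcal C^{1,b-1}\ \text{ if }1<b<2 .
\end{equation}

Finally, a radius $r$ is called \emph{$\delta$-small} on a set $E$ if $\bar B(z,r)\subset\Om$ and $f(z)\le(1+\delta)\inf_{B(z,r)}f$ for all $z\in E$. On a compact subset of $\Om$ every sufficiently small radius is $\delta$-small.

\section{a maximum principle over all scales}

The first lemma says that mollifying with a variable radius preserves subsolutions. It also says that if little is gained in doing so, then $u_r$ grows almost quadratically in $r$.

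\begin{lemma}\label{tilt}
Let $\bar B(z_0,r)\subset\Om$, $t_0=\log r$, $m=\inf_{B(z_0,r)}f$ and $a\in\C^n$. Let $A$ be the complex Hessian at $z_0$ of
\[
z\mapsto U\big(z,\ t_0+r^{-1}\operatorname{Re}(a\cdot(z-z_0))\big).
\]
\begin{itemize}
\item[(i)] $A>0$ and $\det A\ge m$. If $|a|\le1$, then $A\le\Delta u_r(z_0)\,I$.
\item[(ii)] For each $b\in(0,2)$ there is $\delta=\delta(n,b)\in(0,1)$ such that $\det A\le(1+\delta)^{n+1}m$ implies $U_{tt}>bU_t$ at $(z_0,t_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
By translation and scaling we may take $z_0=0$ and $r=1$. Since $\rho$ is radial, the function in question equals $\int u(z+e^{a\cdot z}y)\rho(y)\,dy$. Suppose first that $u$ is smooth and $\det\He u\ge1$ on $\bar B_1$. Then
\[
A=\int H_y\,\rho(y)\,dy,\qquad H_y[\xi]=\He u(y)[T_y\xi],\qquad T_y\xi=\xi+(a\cdot\xi)y ,
\]
and $\det H_y\ge|1+a\cdot y|^2$. By Jensen's formula,
\[
J(a):=\int\log|1+a\cdot y|^2\rho\,dy=2\int\log^+|a\cdot y|\,\rho\,dy\ge0 .
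\]
Let $\lambda_i(y)$ be the eigenvalues of $H_y$ relative to $A$. Since $\int\sum\lambda_i\,\rho\,dy=n$, we get
\begin{equation}\label{defect}
0\le\int\sum_i(\lambda_i-1-\log\lambda_i)\,\rho\,dy\le\log\det A-J(a).
\end{equation}
Thus $\det A\ge1$. The upper bound in (i) follows from $|T_y\xi|\le2|\xi|$. For general $u$ we obtain (i) by mollifying, using \eqref{sub}, and multiplying by a constant.

Suppose (ii) fails. Note that $U_t>0$. After mollifying and slightly increasing $b<2$, we obtain smooth psh functions $u^k$ with $\det\He u^k\ge1$ on $\bar B_1$, and vectors $a_k$, such that
\[
\det A_k\to1,\qquad U^k_{tt}(0,0)\le b\,U^k_t(0,0).
\]
By \eqref{defect}, $J(a_k)\to0$ and $\max_i|\lambda^k_i-1|\to0$ in $L^1(\rho\,dy)$. The function $J$ is increasing in $|a|$ and positive for $|a|>1$. So along a subsequence $a_k\to a$ with $|a|\le1$.

Now divide $u^k$ by $\tr A_k$. Along a further subsequence $A_k\to A\ge0$ with $\tr A=1$, and $H^k_y\to A$ in $L^1_{loc}(B_1)$. The limit maps $T_y$ are invertible for $|y|<1$. Hence $\He u^k(y)$ converges in $L^1_{loc}(B_1)$ to the locally bounded form $\xi\mapsto A[T_y^{-1}\xi]$. Its value at $\xi=y$ is $A[y]/|1+a\cdot y|^2$.

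Let $m_k(t)$ be the mean of $u^k$ over the sphere $|y|=e^t$, $t<0$, and let $\langle\cdot\rangle_t$ denote the mean over this sphere. Then $m_k''(t)=4\langle\He u^k(y)[y]\rangle_t\ge0$ converges in $L^1_{loc}(-\infty,0)$ to
\[
h(t)=4\Big\langle\frac{A[y]}{|1+a\cdot y|^2}\Big\rangle_t=4\Big\langle\frac{A[y]}{1-|a\cdot y|^2}\Big\rangle_t .
\]
(For the last equality, average over $y\mapsto e^{i\theta}y$.) Moreover
\[
\int_{-\infty}^tm_k''=m_k'(t)=c_ne^{(2-2n)t}\int_{B_{e^t}}\Delta u^k ,
\]
and the limit of this in $k$ is $O(e^{2t})$ as $t\to-\infty$. So $m_k''\to h$ in $L^1(-\infty,t_1)$ for every $t_1<0$.

Let $\kappa(t)=c_n'e^{2nt}\rho(e^t)$ be the density of $\log|y|$ under $\rho\,dy$, and put $K(t)=\int_t^0\kappa$. Then
\[
0\ge U^k_{tt}(0,0)-b\,U_t^k(0,0)=\int_{-\infty}^0m_k''\,(\kappa-bK)\,dt .
\]
The weight $\kappa-bK$ is bounded. It is nonnegative near $t=0$, because $K(t)\le|t|e^{2n|t|}\kappa(t)$. Fatou's lemma therefore gives $\int h\,(\kappa-bK)\le0$.

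On the other hand, $e^{-2t}h(t)$ is positive and nondecreasing, and $h(t)=O(1/|t|)$ as $t\to0$. Hence $0<\int h\kappa<\infty$ and $\int_{-\infty}^th\le h(t)/2$. By Fubini's theorem $\int hK\le\frac12\int h\kappa$. So $\int h(\kappa-bK)\ge(1-b/2)\int h\kappa>0$, a contradiction.
\end{proof}

\begin{proposition}\label{mp}
Let $b\in(0,2)$ and $\delta=\delta(n,b)$. Let $D\Subset\Om$ be open, let $v\in\mathcal C(\bar D)$ be smooth and psh in $D$, and put $\phi=u-v$. Consider
\[
\Phi(z,t)=g\big(t+N\phi(z)\big)+\ep\phi(z),
\]
where $N,\ep\ge0$ and $g\in\mathcal C^\infty(\mathbb R)$ satisfies
\[
g'>0,\qquad g''\le bg',\qquad \ep+Ng'\le\delta .
\]
Assume that $e^{t_1}$ is $\delta$-small on $\bar D$ and that $\Phi\ge0$ on $\bar D\times(-\infty,t_1]$. If the inequality $w(z,e^t)\le\Phi(z,t)$ holds at the points of this set where $z\in\pa D$ or $t=t_1$, then it holds on the whole set.
\end{proposition}

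\begin{proof}
Suppose not. Since $w\to0$ uniformly as $t\to-\infty$, the function $w(z,e^t)-\Phi(z,t)$ attains a positive maximum $c$ at a point $(z_0,t_0)$ with $z_0\in D$ and $t_0<t_1$. Define a smooth function $\psi(z,t)$ implicitly by
\begin{equation}\label{impl}
(1+\ep)\psi+g(t+N\psi)=U(z,t)-v(z)-c .
\end{equation}
The left side is strictly increasing in $\psi$, and $w=U-v-\phi$. Therefore $\psi(z,t)\le\phi(z)$, with equality at $(z_0,t_0)$. In particular $\psi_t=0$ and $\psi_{tt}\le0$ there. Differentiating \eqref{impl} in $t$ at this point gives
\begin{equation}\label{slow}
U_t=g',\qquad U_{tt}\le g''\le b\,U_t .
\end{equation}

Let $\tau$ be the real affine function with $\tau(z_0)=t_0$ and $d\tau=-N\,d_z\psi(z_0,t_0)$. Put $\tilde\psi(z)=\psi(z,\tau(z))$. The differential of $\tau+N\tilde\psi$ vanishes at $z_0$. So when we substitute $t=\tau(z)$ in \eqref{impl} and take the complex Hessian at $z_0$, the term with $g''$ drops out. We obtain
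\[
(1+\sigma)\He\tilde\psi=A-\He v,\qquad \sigma=\ep+Ng'\in[0,\delta],
\]
where $A$ is as in Lemma \ref{tilt} for a suitable $a$. The function $v+\tilde\psi$ touches $u$ from below at $z_0$, and its complex Hessian there is
\[
\frac{A+\sigma\He v}{1+\sigma}\ge\frac A{1+\delta}.
\]
By \eqref{visc}, $\det A\le(1+\delta)^nf(z_0)\le(1+\delta)^{n+1}m$. Now Lemma \ref{tilt}(ii) contradicts \eqref{slow}.
\end{proof}

As a first application, a good bound at one scale propagates to all smaller scales.

\begin{proposition}\label{one}
For $2-2/n<b<2$ there are $\delta_1,c_1>0$, depending only on $n$ and $b$, with the following property. Let $r$ be $\delta_1$-small on $\bar B(x,R)$ and let $f\ge\lambda$ on $B(x,R+r)$. If $M>0$,
\[
w(\cdot,r)\le M\ \text{ on }\bar B(x,R),\qquad\text{and}\qquad M^n\le c_1\lambda\,r^{2n-2}R^2,
\]
then $w(\cdot,r')\le4M(r'/r)^b$ on $B(x,R/2)$ for all $r'\le r$.
\end{proposition}

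\begin{proof}
Put $b^+=(b+2)/2$, $\delta_1=\delta(n,b^+)$ and $\ep=\min(\delta_1,2^{-b}-2^{-b^+})$.

We first make one step. Suppose that $w(\cdot,r)\le M$ on a ball $\bar B(y,d)\subset\bar B(x,R)$. By \eqref{sub} and \eqref{lap}, on this ball $\He u_{r/2}\ge\mu I$ with $\mu=c_n\lambda(r^2/M)^{n-1}$. So $v=u_{r/2}-\mu|z-y|^2-M$ is psh there, and $\phi=u-v$ satisfies
\[
\phi\ge\mu|z-y|^2,\qquad\phi(y)\le M .
\]
Assume that $M\le\ep\mu d^2$, that is,
\begin{equation}\label{step}
M^n\le c_n\ep\lambda\,r^{2n-2}d^2 .
\end{equation}
Then Proposition \ref{mp} applies with $D=B(y,d)$, $t_1=\log r$ and $\Phi=M(e^t/r)^{b^+}+\ep\phi$. It gives
\[
w(y,r/2)\le(2^{-b^+}+\ep)M\le2^{-b}M .
\]

Now let $2\sigma=nb-2n+2>0$ and
\[
r_k=2^{-k}r,\qquad M_k=2^{-kb}M,\qquad d_k=\tfrac12R(1-2^{-\sigma})2^{-k\sigma}.
\]
The ratio $M_k^n/(r_k^{2n-2}d_k^2)$ does not depend on $k$. Hence, if $c_1$ is small, \eqref{step} holds for every triple $(M_k,r_k,d_k)$. By induction $w(\cdot,r_k)\le M_k$ on $\bar B(x,R-\sum_{j<k}d_j)$. Since $\sum d_j=R/2$ and $w$ is monotone in the radius, the claim follows.
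\end{proof}

From now on we fix $b$ with
\[
2-\frac{\al}{n(2+\al)-1}<b<2 .
\]
Then $b>2-2/n$. By \eqref{morrey} and Theorem \ref{llz}, a point is regular as soon as $w(\cdot,r)\le Cr^b$ near it for all small $r$. In particular, \emph{the hypotheses of Proposition \ref{one} imply that $x$ is regular}.

\section{proof of main result}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Near a regular point $u$ is itself strictly psh, so only the converse needs proof. Take $x=0$ and subtract a pluriharmonic polynomial, which changes neither the equation nor $w$. We may then assume that $u(0)=0$ and $u\ge2\kappa|z|^2$ on $\bar B_d$, where $\kappa>0$ and $\bar B_{2d}\subset\Om$. Put $\phi=u-\kappa|z|^2$.

Given $\ep\in(0,1)$, choose $r_0<d$ which is $\ep$-small on $\bar B_d$ and satisfies $w(\cdot,r_0)\le\ep\kappa d^2$ there. We claim that, with $K$ independent of $\ep$,
\begin{equation}\label{pseudo}
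w(z,r)\le Kr^2+\ep\phi(z)\qquad(z\in\bar B_d,\ 0<r\le r_0).
\end{equation}
Otherwise $w-Kr^2-\ep\phi$ has a positive maximum at some $(z_0,r)$ with $z_0\in B_d$ and $0<r\le r_0$. There $\pa_ru_r\ge2Kr$. So $H=\He u_r(z_0)$ has $\tr H\ge K$ by \eqref{lap}. Also, up to an additive constant, $(u_r+\ep\kappa|z|^2)/(1+\ep)$ touches $u$ from below at $z_0$. By \eqref{visc} and \eqref{sub},
\[
\det H\,(1+\ep\kappa\tr H^{-1})\le\det(H+\ep\kappa I)\le(1+\ep)^nf(z_0)\le(1+\ep)^{n+1}\det H .
\]
Thus $\tr H^{-1}\le2^{n+1}/\kappa$ and $\det H\le2^nf(z_0)$. These two bounds control $\tr H$ in terms of $n$, $\kappa$ and $\sup_{B_d}f$. For large $K$ this is a contradiction, and \eqref{pseudo} follows.

Taking $z=0$ in \eqref{pseudo} gives $u_{r_0}(0)\le Kr_0^2$. Since $u$ is nonnegative and subharmonic, $u\le CKR^2$ on $\bar B_R$, where $R=r_0/4$. For $r=\sqrt\ep R$, \eqref{pseudo} now gives $w(\cdot,r)\le M:=C'Kr^2$ on $\bar B_R$. Finally $M^n=(C'K)^n\ep\,r^{2n-2}R^2$, so Proposition \ref{one} applies when $\ep$ is small.
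\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $\mathcal R=\Om\setminus\Sing(u)$ and fix a ball $B\Subset\Om$. Choose $\chi_j\in\mathcal C_c(\mathcal R)$ with $0\le\chi_j\uparrow1_{\mathcal R}$. Let $v^j$ solve $\det\He v^j=\chi_jf$ in $B$ with $v^j=u$ on $\pa B$. By comparison $v^j\ge u$. We estimate $v^j-u$ from above by Aleksandrov's method, used in the complex setting as in \cite{B4}.

On a concentric ball $B'\Subset B$, and for small $r,\ep>0$, put
\[
\psi=u-(v^j)_r-\ep|z|^2 .
\]
Let $\Gamma$ be the set of points of $B'$ at which $\psi$ is touched by an affine function lying below it on $B'$. At each such point a smooth strictly psh function touches $u$ from below. By part (a), $\Gamma\subset\mathcal R$. So $\psi$ is $\mathcal C^2$ near $\Gamma$, and its real Hessian $D^2\psi$ is nonnegative on $\Gamma$.

A nonnegative real Hessian satisfies $\det D^2\psi\le4^n(\det\He\psi)^2$. The determinant is superadditive on nonnegative matrices, so \eqref{sub} gives
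\[
0\le\det\He\psi(z)\le f(z)-\inf_{B(z,r)}\chi_jf\qquad(z\in\Gamma).
\]
The set $D\psi(\Gamma)$ contains the open ball of radius $(\min_{\pa B'}\psi-\min_{\bar B'}\psi)/\diam B$ about the origin. By the area formula,
\[
\Big(\min_{\pa B'}\psi-\min_{\bar B'}\psi\Big)^{2n}\le C\int_{\mathcal R\cap B'}\Big(f(z)-\inf_{B(z,r)}\chi_jf\Big)^2dz ,
\]
where $C$ depends only on $n$ and $B$. Letting $r,\ep\to0$ and then $B'\uparrow B$, we find
\[
\sup_B\,(v^j-u)^{2n}\le C\int_{\mathcal R\cap B}(1-\chi_j)^2f^2\longrightarrow0\qquad(j\to\infty).
\]
Hence $v^j\to u$ uniformly, and so $\chi_jf\to f$ weakly in $B$. But $\chi_jf\to1_{\mathcal R}f$, and $f>0$. Therefore $B\setminus\mathcal R$ has measure zero.
\end{proof}

Under the second hypothesis of Theorem \ref{main}(c) we have $w(\cdot,r)=o(r^{2-2/n})$ locally uniformly. So Proposition \ref{one} applies at every point, with $R$ fixed and $r$ small. The Sobolev case needs Theorem \ref{second}(a), and is proved in Section \ref{sob}.

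\section{regularity from a boundary condition}

\begin{proof}[Proof of Theorem \ref{second}(a)]
Let $v(x_0)-u(x_0)\ge2\theta$ with $0<\theta\le1$. Choose an open set $D\Subset\Om$ containing the compact set $\{v-u\ge\theta\}$. By Dini's argument, $v_r-u<\theta$ on $\pa D$ for small $r$. Replacing $v$ by $v_r-\theta$, we may assume that $v$ is smooth and psh near $\bar D$ and that $\phi=u-v$ satisfies
\[
\phi\ge0\ \text{ on }\pa D,\qquad\phi(x_0)\le-\theta .
\]
Multiplying a modulus by a constant does not affect \eqref{Q}. So $u$ and $\phi$ have a common modulus $\om$ satisfying \eqref{Q} near $\bar D$. In particular $w(\cdot,r)\le\om(r)$ on $\bar D$ for small $r$.

For large $\ell$ define $L(\ell)$ by $\om(e^{-L(\ell)})=e^{-\ell}$. The function $L$ is increasing and $L(\ell)\ge\ell$. By Fubini's theorem, \eqref{Q} means that
\begin{equation}\label{QL}
\int^\infty\frac{d\ell}{L(\ell)}=\infty .
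\end{equation}

Let $\delta=\delta(n,b)$ and $b^+=(b+2)/2$. Fix $\eta\in(0,1/12)$ so small that $b'=b(1-6\eta)$ satisfies $nb'-2n+2>4\eta$, and put $\Lambda=1/(\eta(b^+-b))$. Write $E(s)=\{z\in\bar D:\phi(z)\le s\}$, and consider the statement
\[
G(s,\ell):\qquad w(z,r)\le r^b\quad\text{for all }z\in E(s),\ r\le e^{-\eta\ell}.
\]
Put $h(\ell)=\eta\theta\ell/L(\ell)$, so that $h(\ell)<\theta$. Call $\ell$ \emph{good} if
\[
L(\ell)\le\ell^2\qquad\text{and}\qquad\om(e^{-\eta\ell})\le\tfrac12\delta\,h(\ell).
\]

\emph{Step 1. If $\ell$ is good and large, independently of $s\le-\theta$, then $G(s,\ell)$ implies $G(s+h(\ell)/2,\Lambda\ell)$.}

Write $L=L(\ell)$, $h=h(\ell)$ and $N=L/\theta$, so that $Nh=\eta\ell$. We apply Proposition \ref{mp} on $D\cap\{\phi>s\}$, with $t_1=-\eta\ell$ and
\[
\Phi=\frac{\delta}{bN}\log\big(1+e^{bX}\big)+e^{-\ell},\qquad X=t+N(\phi-s)+2\eta\ell .
\]
This function has the required form, with $\ep=0$. We check that $w\le\Phi$ on the boundary.

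\emph{Case 1: $t=t_1$, or $z\in\pa D$ and $t\ge-L$.} Here $X\ge\eta\ell$; in the second situation this is because $N(\phi-s)\ge N\theta=L$. So $\Phi\ge\delta X/N\ge\delta h\ge\om(e^{-\eta\ell})\ge w$.

\emph{Case 2: $z\in\pa D$ and $t\le-L$.} Here $w\le\om(e^{-L})=e^{-\ell}\le\Phi$.

\emph{Case 3: $\phi(z)=s$.} We have $X\ge t+\eta\ell$, $t+\eta\ell\le0$ and $N\le\ell^2/\theta$. Thus for large $\ell$
\[
\Phi\ge\frac{\delta}{2bN}\,e^{b(t+\eta\ell)}\ge e^{bt}\ge w ,
\]
where the last inequality is $G(s,\ell)$.

Hence $w\le\Phi$. Take $r=e^{-\ell/2}$ and $t=\log r$. Where $s<\phi\le s+h$ we have $X\le-\ell/2+3\eta\ell$, so $\Phi\le r^{b'}+r^2$. Together with $G(s,\ell)$ this gives
\[
w(\cdot,r)\le M:=2r^{b'}\quad\text{on }E(s+h).
\]

Let $x\in E(s+h/2)$ and $R=e^{-\eta\ell}=r^{2\eta}$. Since $\om(R)\le h/2$, we have $\phi\le s+h<0$ on $\bar B(x,R)$. So this ball misses $\pa D$ and lies in $E(s+h)$. Moreover
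\[
M^n\big/(r^{2n-2}R^2)=2^nr^{nb'-2n+2-4\eta},
\]
which is small for large $\ell$. Proposition \ref{one}, with the exponent $b^+$, yields for $r'\le r$
\[
w(x,r')\le8r^{b'-b^+}(r')^{b^+}\le e^{\ell}(r')^{b^+}.
\]
This is at most $(r')^b$ when $r'\le e^{-\eta\Lambda\ell}$. Step 1 is proved.

\emph{Step 2. Put $\ell_j=\Lambda^j$. The sum of $h(\ell_j)$ over the good $\ell_j$ diverges.}

For large $j$ write $L_j=L(\ell_j)$ and $a_j=\ell_j/L_j$. By \eqref{QL} and monotonicity, $\sum a_j=\infty$. The indices with $L_j>\ell_j^2$ contribute at most $\sum\Lambda^{-j}$.

Suppose that $\ell_j$ violates the second condition, so that $a_j\le C\om(e^{-\eta\ell_j})$. Let $i=i(j)$ be the largest index with $L_i\le\eta\ell_j$; it exists for large $j$, and $i<j$. Then
\[
a_j\le Ce^{-\ell_i}\qquad\text{and}\qquad a_j\le\ell_j/L_{i+1}<1/\eta .
\]
Hence $a_j\le Ce^{-\ell_i/2}(\ell_j/L_{i+1})^{1/2}$. For fixed $i$, the numbers $\ell_j/L_{i+1}$ with $i(j)=i$ belong to a geometric progression and are less than $1/\eta$. So all these indices together contribute at most $C\sum_ie^{-\ell_i/2}<\infty$. This proves Step 2.

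\emph{Step 3.} For $s<\min\phi$ the statement $G(s,\ell)$ is vacuous. Also $G(s,\ell)$ implies $G(s,\ell')$ for $\ell'\ge\ell$. Starting from such an $s$, apply Step 1 at the successive large good $\ell_j$. By Step 2, after finitely many applications we reach $G(s,\ell)$ with $s>-\theta$. Then $x_0$ is an interior point of $E(s)$, so it is regular.

If $u$ tends to $0$ at $\pa\Om$, then $u<0$ in $\Om$ and we may take $v=0$.
\end{proof}

\begin{remark}
Let $u$ have a modulus satisfying \eqref{Q} on compact subsets. For a ball $B\Subset\Om$ let $P$ be the maximal psh function in $B$ with the boundary values of $u$. Then
\[
\Sing(u)\cap B=\{z\in B: u(z)=P(z)\}.
\]
Indeed, Theorem \ref{second}(a) with $v=P$ gives one inclusion. Conversely, near a regular point a small bump can be added to $u$ without losing plurisubharmonicity, so $u<P$ there.
\end{remark}

\begin{proof}[Proof of Corollary \ref{lip}]
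Let $d$ be the distance to $\pa\Om$. By Harrington \cite{Ha} there are $\eta\in(0,1)$ and a psh function $\varrho$ on $\Om$ with $C^{-1}d^\eta\le-\varrho\le Cd^\eta$. So $\Om$ is hyperconvex, and the solution $u\in\mathcal C(\bar\Om)$ exists by \cite{B1}. By Theorem \ref{second}(a) it suffices to show that $u$ is H\"older continuous.

Let $\bar\Om\subset B_R$ and let $\ep$ be small. Choose a continuous function $0\le f_\ep\le\sup f$ which equals $\sup f$ within distance $\ep$ of $\pa\Om$ and vanishes beyond distance $2\ep$. Then $\|f_\ep\|_{L^2}\le C\ep^{1/2}$. Let $\psi_1$ solve $\det\He\psi_1=f_\ep$ in $B_R$ with zero boundary values. The estimate $\sup|\psi_1|\le C\|f_\ep\|_{L^2}^{1/n}$ (see \cite{Ko}) gives $\psi_1\ge-C\ep^{1/2n}$.

Put $\psi_2=\max\{C_1(|z|^2-R^2),\,C_2\ep^{-\eta}\varrho\}$. Here $C_1^n=\sup f$, and $C_2$ is so large that the first entry is the larger one on $\{d\ge\ep\}$. Then $\psi_1+\psi_2$ is a negative subsolution, so
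\[
u\ge-C\ep^{1/2n}-C(d/\ep)^\eta .
\]
Taking $\ep=\sqrt{d(z)}$ gives $|u|\le Cd^\gamma$ for some $\gamma>0$. For small $\xi\in\C^n$, the comparison principle on $\Om\cap(\Om-\xi)$ now yields
\[
u(z+\xi)+C|\xi|^{\al/n}(|z|^2-R^2)-C|\xi|^\gamma\le u(z).
\]
Hence $u$ is H\"older continuous.
\end{proof}

\section{the critical Sobolev exponent}\label{sob}

\begin{proof}[End of the proof of Theorem \ref{main}(c)]
Let $p=n(n-1)$ and $G=\Delta u\in L^p_{loc}$. Given a point of $\Om$, we translate and scale so that it is the origin and $\bar B_2\subset\Om$. We will show that $u$ is H\"older continuous near $0$, and then construct a function $v$ as in Theorem \ref{second}(a). There are three parameters $\kappa,M,\ep$, chosen in this order. The constants $c,C,c_0$ do not depend on them. Put $\eta=\ep^{2-2/n}$.

Fix a smooth function $0\le\zeta\le1$ which equals $1$ on $B_{1/2}$ and is positive exactly on $B_1$. Let $r(z)=\ep\zeta(z)^2$. For small $\ep$ we have $|Dr|\le1/2$. So $r(z)/2\le r(y)\le2r(z)$ for $y\in B(z,r(z))$, and this ball lies in $B_1$. Define
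\[
V(z)=u_{r(z)}(z),\qquad\bar G(z)=G_{r(z)}(z).
\]
The function $V\ge u$ is smooth in $B_1$, and $V-u\to0$ at $\pa B_1$. By the chain rule $\He V=A_z+U_t\,\He\log r$, where $A_z$ is the matrix of Lemma \ref{tilt} at $(z,\log r(z))$, with $|a|\le1$. We have $|\He\log r|\le C\zeta^{-2}$, and $\He\log r=0$ on $B_{1/2}$. Thus Lemma \ref{tilt}(i) and \eqref{lap} give
\begin{equation}\label{HV}
\det A_z\ge f(z)-C\ep^\al,\qquad A_z\ge c\,\bar G^{1-n}I,\qquad\He V\ge A_z-C\ep r\bar G\,1_{\{|z|\ge1/2\}}I .
\end{equation}

We compensate for large values of $\bar G$ by a logarithmic potential. Let $\nu$ be the measure $G^p\,dy$ restricted to $\{G>M\}\cap(B_1\setminus B_{1/4})$. Its mass $|\nu|$ tends to $0$ as $M\to\infty$. Put
\[
\psi(z)=\int\log\frac{|z-y|^2+r(y)^2}{5}\,d\nu(y),\qquad h(z)=\frac{\nu\big(B(z,r(z))\big)}{r(z)^2}.
\]
Then $\psi$ is smooth, psh and nonpositive in $B_1$, and $\psi\ge-C|\nu|$ on $B_{1/8}$. Since $\He\log(|z|^2+s^2)\ge s^2(|z|^2+s^2)^{-2}I$, we also have $\He\psi\ge c\,hI$. As $(2n-2)/p=2/n$, H\"older's inequality gives, for $3/8\le|z|<1$,
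\begin{equation}\label{Gbar}
\bar G\le M+Cr^{-2/n}h^{1/p}\le Cr^{-2/n}k,\qquad k:=h^{1/p}+M\ep^{2/n}.
\end{equation}
In particular $\ep r\bar G\le C\eta k$ there. By Young's inequality, for each $\kappa>0$ there is $C_\kappa$, independent of $M$ and $\ep$, such that
\[
W=V+\kappa\eta(|z|^2-1)+C_\kappa\eta\,\psi\quad\text{satisfies}\quad\He W\ge A_z\ \text{ in }B_1 ,
\]
provided that $M\ep^{2/n}$ is small in terms of $\kappa$. Also $\limsup_{z\to\pa B_1}(W-u)\le0$.

First take $\kappa=M=1$. By \eqref{HV}, $W+C\ep^{\al/n}(|z|^2-1)$ is a subsolution, so it lies below $u$. On $B_{1/8}$ this gives $w(\cdot,\ep)=O(\ep^{\al/n})$ as $\ep\to0$. By \eqref{morrey}, $u$ is H\"older continuous near $0$. The point was arbitrary, so $u$ is locally H\"older continuous in $\Om$.

Next consider the annulus $3/8\le|z|\le1/2$, where $r=\ep$. If $M\ep^{2/n}\le1$, then either $h\ge1$ or $k\le2$. So \eqref{HV} and \eqref{Gbar} give
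\[
A_z+\eta\He\psi\ge c\eta\,(k^{1-n}+h)I\ge c_0\eta I .
\]
Fix $\chi\in\mathcal C_c^\infty(B_{1/2})$ which equals a constant $\chi_0>0$ on $B_{3/8}$ and satisfies $\He\chi\ge-c_0I$. Then $v=W+\eta(\psi+\chi)$ is psh in $B_1$, we have $\limsup_{z\to\pa B_1}(v-u)\le0$, and
\[
v(0)-u(0)\ge\eta\big(\chi_0-\kappa-C(C_\kappa+1)|\nu|\big).
\]
This is positive if we take $\kappa=\chi_0/2$, then $M$ large, and then $\ep$ small. By Theorem \ref{second}(a) the origin is regular.
\end{proof}

\section{sharpness of the condition on the modulus}

\begin{proof}[Proof of Theorem \ref{second}(b)]
As in \cite{WW}, we build a solution on $\C^2$ from a harmonic function of three real variables by a partial Legendre transform.

\emph{The source.} Since \eqref{Q} fails, the increasing function $\log(1/\om(e^{-L}))$ is integrable against $L^{-2}dL$ at infinity. It is therefore $o(L)$, so $\om(h)\ge\sqrt h$ for small $h$. Put
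\[
\tau(L)=\om(e^{-2L})/L^2\qquad(L\ge L_0),
\]
where $L_0\ge1$ is so large that $\tau\le1$. Then $\log(1/\tau)$ is also integrable against $L^{-2}dL$. Choose a positive nondecreasing function $N(L)\to\infty$ with $\int_{L_0}^\infty N\,(1+\log(1/\tau))L^{-2}dL<\infty$. Let $\mu$ be the image of $N(L)L^{-2}dL$ under $L\mapsto1+\tau(L)$. It is a finite measure on $(1,2]$, and
\begin{equation}\label{mu}
\int\log\frac1{s-1}\,d\mu(s)<\infty,\qquad\mu\big((1,1+\tau(L)]\big)\ge\frac{N(L)}L .
\end{equation}

\emph{The solution.} For $r>0$ and $q\in\mathbb R$ write $R(q)=\sqrt{r^2+q^2}$ and $G(r,q)=q\log(R(q)+q)-R(q)$. Then
\[
G_q=\log(R+q),\qquad rG_r=q-R,\qquad G_{qq}=1/R=-r^{-1}(rG_r)_r .
\]
Define
\[
F(r,p)=\tfrac12G(r,p)+\int G(r,s-p)\,d\mu(s).
\]
We have $F_{pp}=-r^{-1}(rF_r)_r>0$ and
\[
F_p=\tfrac12\log(R(p)+p)-\log E,\qquad\log E:=\int\log\big(R(s-p)+s-p\big)\,d\mu(s).
\]
So $F_p(r,\cdot)$ is an increasing bijection of $\mathbb R$. For $z_1z_2\ne0$ put $r=|z_1z_2|$, define $p=p(z)$ by $F_p(r,p)=\log|z_2|$, and set
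\[
u(z)=p\log|z_2|-F(r,p).
\]
In the variables $t=\log r$ and $x=\log|z_2|$ we have $u_{xx}=1/F_{pp}>0$ and $u_{tt}u_{xx}-u_{tx}^2=-F_{tt}/F_{pp}=r^2$. Hence, off the axes, $u$ is smooth and psh with $\det\He u=1/16$. Moreover
\begin{equation}\label{zz}
|z_1|^2=(R(p)-p)E^2,\qquad|z_2|^2=(R(p)+p)E^{-2}.
\end{equation}
The derivatives $y_j=\pa u/\pa\log|z_j|$ are positive, and are given by
\[
y_1=\tfrac12(R(p)-p)+\int\big(R(s-p)+p-s\big)\,d\mu(s),\qquad y_2=y_1+p .
\]

\emph{The modulus.} Let $|z_1|,|z_2|\le K$; constants now depend on $K$ and $\mu$. If $p\le1/2$, then $E\ge1$, so $R(p)-p\le|z_1|^2$ by \eqref{zz}. If $p\ge1/2$, then $R(p)-p\le r^2$. In both cases $R(p)-p\le C|z_1|^2$, and so $p\ge-C$. It follows that $E\le C$, and then \eqref{zz} gives $R(p)+p\le C|z_2|^2$. Using $R(q)\le r+|q|$ we obtain
\begin{equation}\label{yy}
c|z_1|^2\le y_1\le C|z_1|+C(p-1)_+,\qquad0<y_2\le C|z_2| .
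\end{equation}

Let $L=\log(1/|z_1|)$ be large, and suppose $p>1$. Then $E\ge c$ by \eqref{zz}. The integrand in $\log E$ is at most $\log r\le-L+C$ for $s\le p$, and at most $C$ for all $s$. Hence $\mu((1,p])\le C/L$. Comparing with \eqref{mu}, we conclude that
\begin{equation}\label{pp}
p<1+\tau(L)\qquad\text{for large }L .
\end{equation}

By \eqref{yy}, $u$ is Lipschitz in $z_2$. When $|z_1|$ runs over an interval of small length $h$, the change in $u$ is the integral of $y_1\,d\log|z_1|$. The part with $|z_1|\ge\sqrt h$ contributes at most $C\sqrt h$. By \eqref{yy} and \eqref{pp} the rest contributes at most
\[
C\sqrt h+C\int_{\frac12\log(1/h)}^\infty\tau(L)\,dL\le C\sqrt h+C\om(h).
\]
Thus $u$ extends to $\C^2$, with modulus $C\om$ on bounded sets. The axes are pluripolar, so the extension is psh and solves $\det\He u=1/16$ on $\C^2$.

\emph{The singularity.} By \eqref{mu}, the formula $\log a=\frac12\log2-\int\log(2(s-1))\,d\mu(s)$ defines a finite number $a>0$. For fixed $p_0\in(0,1)$,
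\[
\lim_{r\to0}F_p(r,p_0)=\tfrac12\log(2p_0)-\int\log(2(s-p_0))\,d\mu(s)\le\log a .
\]
So if $|z_2|>a$ is fixed and $z_1\to0$, then $\liminf p\ge1$. By \eqref{pp} and \eqref{yy}, $p\to1$, $y_1\to0$ and $y_2\to1$. Therefore
\[
u(0,z_2)=\log|z_2|+\mathrm{const}\qquad(|z_2|>a).
\]
Since $u$ is harmonic on this curve and $\det\He u=1/16$, it is not $\mathcal C^2$ near any point of the curve.

\emph{The domain.} The radial subharmonic function $u(z_1,0)$ is nonconstant by \eqref{yy}, so it tends to infinity. As $u$ increases in $|z_1|$ and in $|z_2|$, we have $u(z)\ge\max\{u(z_1,0),u(0,z_2)\}\to\infty$ as $|z|\to\infty$. Put
\[
\tilde u=4u(z_1,z_2)+|z_3|^2+\dots+|z_n|^2-c,\qquad\Om=\{\tilde u<0\},
\]
with $c$ so large that $(0,2a,0,\dots,0)\in\Om$. Then $\Om$ is a bounded hyperconvex complete Reinhardt domain, and $\tilde u$ has all the required properties.
\end{proof}

\end{document}
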